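# Data Reduction for Coloring Constraints below the Degree Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** The standard kernel for coloring and constraint satisfaction problems keeps $O(n^d)$ constraints when these are described by polynomials of degree $d$. We show that, over the reals, the exponent $d$ can be replaced by a fractional transversal number of the linear space spanned by the constraint relation, at the cost of a factor $n^{o(1)}$. This gives a near-linear kernel for an NP-complete Boolean problem that is not balanced. It also determines the non-redundancy of the predicate BoolBCK to be $n^{1+o(1)}$, where the best known bound was $n^{3/2+o(1)}$. For every rational subspace we obtain the exact worst-case kernel exponent of the relations it contains, unless NP ⊆ coNP/poly. The proofs rest on a structure theorem: on a large part of any system of real linear constraints of a fixed shape, all solutions are close to sums of local functions.

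## 1. Introduction

How far can a coloring instance be shrunk in polynomial time? Jansen and Kratsch [13] studied this question for $q$-Coloring on graphs that are $k$ vertex deletions away from a simple class. In their kernels, the rest of the graph acts on the $k$ deleted vertices through constraints of bounded arity. The degree of the kernel size depends on how many of these constraints must be retained. This leads to the following problem for a fixed finite relation $P\subseteq D^r$.

> **CSP($P$)**
> **Input:** A set $E\subseteq[n]^r$ of constraints.
> **Parameter:** The number $n$ of variables.
> **Question:** Is there an $x\in D^n$ with $x(e):=(x_{e_1},\dots,x_{e_r})\in P$ for all $e\in E$?

The main general tool is the polynomial method of Jansen and Pieterse [15]: describe the constraints by polynomials of degree $d$ and keep a basis, which has size $O(n^d)$. It closed the gap left in [13] for $q$-Coloring parameterized by vertex cover [14].

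Chen, Jansen, and Pieterse [8] showed that degree one, over a suitable ring, suffices for *balanced* Boolean relations. These are the relations that contain every Boolean tuple obtainable as an alternating sum of an odd number of their tuples. They asked whether linear kernels exist only in this case.

The central test case is BoolBCK, the set of the five $3\times3$ permutation matrices other than the identity. Superlinear lower bounds are known for its projections [7], but none for the relation itself. Brakensiek et al. [4] identify it as the frontier problem for Boolean non-redundancy and prove the upper bound $O(n^{3/2}\log^{5/2}n)$.

**Our results.** Let $L$ be the real span of the differences of tuples in $P$. Let $\tau_d(L)\le d$ be the largest fractional transversal number of the supports of $d$ nonzero vectors of $L$. We prove that if $P$ has real degree at most $d$, then CSP($P$) has a kernel with $n^{\tau_d(L)+o(1)}$ constraints. The kernel is deterministic and only deletes constraints.

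*Boolean constraints.* For BoolBCK the exponent is one. Hence balancedness does not characterize the NP-complete Boolean CSPs with near-linear kernels, nor the Boolean relations with near-linear non-redundancy. We do not decide whether a strictly linear bound holds.

*Bounds independent of the degree.* Every relation contained in a subspace $L$ has kernel exponent at most the fractional transversal number of all supports in $L$. We show that this is optimal for every rational $L\neq\{0\}$.

*Coloring.* Consider $q$-Coloring in which some colorings of some $q$-cliques are forbidden. The polynomial method gives exponent $q-1$. We obtain $q/2$ for $q\ge4$, with a matching lower bound for even $q\ge6$.

**Related work.** Non-redundancy was introduced by Bessiere, Carbonnel, and Katsirelos [3], and it also governs sparsifiers [5]. Lagerkvist and Wahlström [16] generalized the polynomial method algebraically. Brakensiek et al. [6] constructed relations with every rational exponent, and our Theorem 3 adapts their construction.

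The closest upper bounds are in [4, 5]. They bound the *dimension* of the solution space of a linear relaxation, using locally decodable codes and rank bounds of the kind introduced in [2]. We describe the *structure* of that space.

Our proof borrows four ideas:

- the link between small-set expansion and the number of large eigenvalues [1];
- local-to-global spectral arguments [12];
- the decomposition into subsystems behind the HVZ theorem for many-body operators [17];
- iterative outlier removal [11].

**Organization.** Section 2 contains definitions. Section 3.1 states the structure theorem and derives the kernels, and Section 3.2 proves it. Section 4 gives lower bounds.

## 2. Preliminaries

**Kernels.** A *kernel* maps an instance in polynomial time to an equivalent instance whose size is bounded in the parameter. A *deleting kernel* returns a subset of the constraints with the same satisfying assignments. For a language with several relations, it can be applied to each relation separately.

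The *non-redundancy* $\mathrm{NRD}(P,n)$ is the largest size of an $n$-variable instance in which no constraint is implied by the others. A deleting kernel with $f(n)$ constraints has bitsize $O(f(n)\log n)$ and shows that $\mathrm{NRD}(P,n)\le f(n)$.

**Proposition 1** ([10]). *Let $p\ge3$ and $\varepsilon>0$. Unless NP ⊆ coNP/poly, $p$-CNF-SAT on $k$ variables has no polynomial-time reduction to instances of bitsize $O(k^{p-\varepsilon})$ of any problem.*

**Proposition 2** (Shearer [9]). *Let $\mathcal T$ be a finite set of $j$-tuples whose projection to each of $I_1,\dots,I_r\subseteq[j]$ has size at most $n$. If weights $w_i\ge0$ satisfy $\sum_{i:a\in I_i}w_i\ge1$ for all $a\in[j]$, then $|\mathcal T|\le n^{\sum_i w_i}$.*

**Relations.** We identify the domain $D$ with a subset of $\mathbb Q^s$. Any injective identification may be used. For nonempty $P\subseteq D^r$, let $\operatorname{aff}P$ be its real affine hull and $L(P)$ the linear space parallel to it.

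We say that $P$ has *degree at most $d$*, where $d\ge1$, if for every $t\in(D^r\cap\operatorname{aff}P)\setminus P$ some real polynomial of degree at most $d$ vanishes on $P$ but not at $t$. Every relation has finite degree, by interpolation.

**Definition 1.** Let $L\subseteq(\mathbb R^s)^r$ be a subspace. The *support* of $\ell\in L$ is $\{i\in[r]:\ell_i\ne0\}$. The *fractional transversal number* of a family of subsets of $[r]$ is the least total of nonnegative weights on $[r]$ that give each member weight at least one. We write $\tau(L)$ for this number for the supports of all nonzero vectors of $L$. We write $\tau_d(L)$ for its maximum over subfamilies of at most $d$ supports. Both are set to one if $L=\{0\}$.

## 3. Positive results

### 3.1. Kernelization upper bounds

**Theorem 1.** *If $P$ has degree at most $d$, then CSP($P$) has a deleting kernel that keeps $O(n^{\tau_d(L(P))+\varepsilon})$ constraints for every $\varepsilon>0$.*

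The algorithm is a linear program. Its analysis uses the next theorem, which need not be constructive.

Let $E$ be a finite set with equivalence relations $\sim_1,\dots,\sim_r$, and let $L\subseteq\mathbb R^r$ be a subspace. A *solution* is a map $y:E\to L$ whose $i$-th coordinate $y_i$ is constant on the classes of $\sim_i$, for every $i$. A set $K\subseteq[r]$ is *dependent* if it contains the support of a nonzero vector of $L$.

**Theorem 2.** *Fix $L\subseteq\mathbb R^r$ and $0<\gamma<1$, and let $N=|E|$ be sufficiently large. There is a set $G\subseteq E$ with $|G|\ge N^{1-\gamma}$, and for each dependent $K$ there are a partition $\mathcal P_K$ of $G$ and a space $U_K\subseteq\mathbb R^G$, such that:*

1. *If $e,e'\in G$ and $e\sim_i e'$ for some $i\in K$, then $e$ and $e'$ lie in the same part of $\mathcal P_K$.*
2. *The space $U_K$ is spanned by functions supported on single parts of $\mathcal P_K$, at most $N^\gamma$ per part.*
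3. *For every solution $y$ and every $i$, the function $y_i|_G$ is within sup-distance $N^{-1/\gamma}\|y\|_\infty$ of $\sum_K U_K$.*

*Proof of Theorem 1.* Let
$$A=\{x\in\mathbb R^{sn}:x(e)\in\operatorname{aff}P\text{ for all }e\in E\}.$$
Gaussian elimination finds a set $E_0\subseteq E$ of at most $sn+1$ constraints that define the same affine space. If $A$ is empty, output $E_0$. Otherwise let $\hat A$ be the span of $\{(1,x):x\in A\}$.

Fix $t\in(D^r\cap\operatorname{aff}P)\setminus P$. Choose a polynomial $p$ of degree at most $d$ that vanishes on $P$ but not at $t$. It may be taken rational, and scaled to be integer-valued on $D^r$. Write $p(u)=\tilde p((1,u)^{\otimes d})$ for a linear form $\tilde p$.

Put $\pi_e(x_0,x)=(x_0,x(e))$ and $\phi_e=\tilde p\circ\pi_e^{\otimes d}$. Let $b\ge1$ bound the absolute values of the coordinates in $D$. Starting with $E_t=E$, apply the following rule exhaustively.

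> **Reduction Rule.** Delete $f$ from $E_t$ if there is no $z\in\hat A^{\otimes d}$ with $\|z\|_\infty\le b^d$, $\phi_f(z)=1$, and $\phi_e(z)=0$ for all $e\in E_t\setminus\{f\}$.

Each test is a linear program of polynomial size. We output $E_0\cup\bigcup_tE_t$.

*Correctness.* Suppose $x\in A\cap D^n$ has $p(x(e))=0$ for all $e\in E_t\setminus\{f\}$, but $p(x(f))=c\ne0$. Then $|c|\ge1$, so $z=(1,x)^{\otimes d}/c$ prevents the deletion of $f$. Thus the rule preserves the set of common zeros in $A\cap D^n$.

An assignment satisfying the output therefore lies in $A$ and has $p(x(e))=0$ for all $e\in E$. In particular $x(e)\ne t$. As this holds for each $t$, the assignment satisfies $E$.

*Size.* Let $N=|E_t|$ at termination. We may assume that $N\ge n$ and that $N$ is large. Apply Theorem 2 to $E_t$ and $L(P)\subseteq\mathbb R^{rs}$, with $\gamma<1/(d+2)$. Each of the $s$ coordinates in position $i$ receives the equivalence relation $e_i=e'_i$. Let $W\subseteq\mathbb R^G$ be spanned by all products of at most $d$ functions from the spaces $U_K$, including the empty product.

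Fix $o\in P$. For $(x_0,x)\in\hat A$, the map $e\mapsto x(e)-x_0o$ is a solution. So for a unit vector $a\in\hat A$, each coordinate of $e\mapsto\pi_e(a)$ is bounded and, on $G$, lies within $O(N^{-1/\gamma})$ of $\mathbb R1+\sum_KU_K$. For unit vectors $a_1,\dots,a_d\in\hat A$, the function $e\mapsto\phi_e(a_1\otimes\dots\otimes a_d)$ is then within $O(N^{-1/\gamma})$ of $W$.

Each $f\in G$ has a tensor $z$ preventing its deletion. In the tensor basis built from an orthonormal basis of $\hat A$, the absolute values of the coefficients of $z$ sum to $O(n^d)$. Hence the indicator of $f$ is within $O(N^{d-1/\gamma})<1/N$ of $W$. The approximating functions form a strictly diagonally dominant matrix, so $|G|\le\dim W$.

To bound $\dim W$, fix dependent sets $K_1,\dots,K_j$ with $j\le d$. A product of spanning functions of $U_{K_1},\dots,U_{K_j}$ vanishes unless their parts $X_1,\dots,X_j$ share an element $e$. By property 1, the variable $e_i$ determines every $X_a$ for which $K_a$ meets position $i$. Each $K_a$ contains a support, so by Proposition 2 there are at most $n^{\tau_d(L(P))}$ such tuples of parts. Therefore
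$$N^{1-\gamma}\le\dim W=O\big(N^{d\gamma}n^{\tau_d(L(P))}\big).$$
Taking $\gamma$ small proves the theorem. ∎

**Corollary 1.** *BoolBCK is not balanced, and CSP(BoolBCK) is NP-complete. It has a deleting kernel with $n^{1+o(1)}$ constraints, and $\mathrm{NRD}(\mathrm{BoolBCK},n)=n^{1+o(1)}$.*

*Proof.* The identity matrix is the sum of the three transpositions minus the two 3-cycles, so the relation is not balanced. Its projection to the first row is the 1-in-3 relation, which gives NP-hardness.

Matrices in the affine hull have all row and column sums equal to one. The identity is thus the only Boolean point of the hull outside the relation. The polynomial $x_{11}x_{22}$ shows that the degree is at most two.

A nonzero vector of $L(P)$ has zero row and column sums. Its support, viewed as an edge set of $K_{3,3}$, has no vertex of degree one and so contains a cycle. Two edge-disjoint cycles in this cubic graph would be vertex-disjoint and would need eight vertices. Hence any two supports intersect, and $\tau_2(L(P))=1$. Theorem 1 gives the upper bound, and disjoint constraints give the lower bound $\Omega(n)$. ∎

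**Corollary 2.** *Every CSP($P$) has a deleting kernel with $n^{\tau(L(P))+o(1)}$ constraints. If all nonzero vectors of $L(P)$ have support of size at least $\Delta$, where $1\le\Delta\le r$, the exponent is at most $r/\Delta$.*

*Proof.* We have $\tau_d\le\tau$ for every $d$. For the second claim, give every position weight $1/\Delta$. ∎

> **$q$-Coloring with Forbidden Patterns**
> **Input:** A graph and a list of *patterns*, each a $q$-clique with a proper $q$-coloring of it.
> **Parameter:** The number $n$ of vertices.
> **Question:** Does the graph have a proper $q$-coloring that extends none of the patterns?

Ordering each clique by its forbidden colors turns a pattern into the relation of all non-identity permutations of $[q]$. A monomial involving at most $q-2$ of the vertices has signed sum zero over all permutations. Thus the polynomial method needs degree $q-1$ over every ring.

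**Corollary 3.** *For $q\ge4$, $q$-Coloring with Forbidden Patterns has a kernel of bitsize $n^{q/2+o(1)}$.*

*Proof.* The relation lies in the hyperplane $\sum_ix_i=q(q+1)/2$, so Corollary 2 applies with $\Delta=2$. The graph itself takes $O(n^2)$ bits. ∎

### 3.2. The structure of solution spaces

We now prove Theorem 2. Solutions form the null space of a linear operator, and each $K\subseteq[r]$ defines a subsystem. After passing to an expanding subset of $E$, we show that spectral gaps in all proper subsystems leave only a few dimensions of the null space unexplained. Such gaps need not exist, so we create them by deleting a few elements and adding new unknowns.

Put $R=2^r$ and $\alpha=\gamma/(2R)$. Constants may depend on $r$, $L$ and $\gamma$. A quantity is *modest* if it is at most $\exp((\log\log N)^{O(1)})$, and *negligible* if it is at most $\exp(-\Omega(\log^2N))$. A modest quantity stays modest when raised to a power $O(\log\log N)$. Every lemma is used a bounded number of times.

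A *type* is a nonempty subset of $[r]$. For a type $K$, the *$K$-classes* of a set $E'\subseteq E$ are its connected components under the relations $\sim_i$ with $i\in K$. Given weights $\omega$ and a class $X$, let $\mu_X$ be the probability measure on $X$ proportional to $\omega$.

**Lemma 1.** *There are $E'\subseteq E$ and $\omega:E'\to[1/N,1]$ with $\omega(E')\ge N^{1-\gamma/2}$ and the following property. If $X$ is a $(J\cup J')$-class of $E'$, $A\subseteq X$ is a union of $J$-classes, and $B\subseteq X$ is a union of $J'$-classes, then*
$$\mu_X(A\cap B)\le\mu_X(A\cup B)^{1+\alpha}.\tag{1}$$

*Proof.* Consider all choices of $E'$ and of numbers $p_K(e)\ge0$, for types $K$ and $e\in E'$, such that $p_K$ sums to at most one on every $K$-class. Put $\omega(e)=\prod_Kp_K(e)^\alpha$ and take a choice maximizing $\omega(E')$. The choice $E'=E$, $p_K=1/N$ shows that the maximum is at least $N^{1-\alpha R}$. Deleting elements only splits classes, so we may assume $\omega>0$.

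Optimizing $p_K$ on a single $K$-class $X$, with everything else fixed, gives $p_K(e)=\mu_X(e)\ge\omega(e)/N$ by Lagrange multipliers. Thus $\omega(e)\ge(\omega(e)/N)^{\alpha R}$. Since $\alpha R\le1/2$, this gives $\omega(e)\ge1/N$.

Let $K=J\cup J'$ and suppose $A\cap B\ne\emptyset$. After deleting the symmetric difference of $A$ and $B$, the set $A\cap B$ is a union of $K$-classes. We may then divide $p_K$ on it by $\mu_X(A\cap B)$. Maximality gives $\mu_X(A\cap B)^{1-\alpha}\le\mu_X(A\cup B)$, which implies (1). ∎

From now on $E$ denotes this subset, and its classes and weights remain fixed. We keep the original value of $N$. Note that $\mu_X(e)\ge N^{-2}$ for $e\in X$.

**Flat operators.** Let $\mathcal H=L^2(E,\omega;\mathbb R^r)$. Write $1_Z$ for multiplication by the indicator of $Z$, and $\mathbb E_J$ for averaging over $J$-classes.

An operator is *$J$-local* if it commutes with $1_X$ for all $J$-classes $X$. It is *$J$-flat* if in addition it maps $L^1(\mu_X)$ to $L^\infty$ with modest norm on each such class. Equivalently, $|Tg|\le\Lambda\,\mathbb E_J|g|$ holds pointwise for a modest $\Lambda$.

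Adjoints of flat operators are flat. A flat operator has modest Hilbert–Schmidt norm on each class. So it has only modestly many singular values above any positive constant on that class.

A subspace is local or flat if its orthogonal projection $\Pi$ is. Since $\Pi=\Pi\Pi^*$, a local subspace is flat exactly when its members satisfy $\|1_Xg\|_\infty\le\Lambda\|g\|_{L^2(\mu_X)}$ on every class, for a modest $\Lambda$.

**Lemma 2.** *Let $T_a$ be $J_a$-flat for $a=1,\dots,m$, where $m$ is constant, and let $1/\eta$ be modest. Then $T_1\cdots T_m$ is within $\eta$, in operator norm, of a $(J_1\cup\dots\cup J_m)$-flat operator.*

*Proof.* Flat operators have modest norm, so by induction it suffices to treat two factors, of types $J$ and $J'$. Work in a $(J\cup J')$-class $X$ with the measure $\mu_X$.

Let $A$ be a union of $J$-classes of measure $a>0$, and let $B=\{\mathbb E_{J'}1_A\ge a^{\alpha/3}\}$. Markov's inequality gives $\mu_X(A\cup B)\le2a^{1-\alpha/3}$. By (1),
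$$\|\mathbb E_{J'}1_A\|_2^2=\langle1_A,\mathbb E_{J'}1_A\rangle\le a^{1+\alpha/3}+\mu_X(A\cap B)\le5a^{1+\alpha/3}.$$
Thus $\|\mathbb E_{J'}1_A\|_2\le3\|1_A\|_p$ for $p=2/(1+\alpha/3)$.

A function $h\ge0$ with $\|h\|_p=1$ is at most $1+\sum_{j=0}^{O(\log N)}2^j1_{\{h>2^j\}}$, and each summand has $p$-norm at most one. Hence $\mathbb E_{J'}\mathbb E_J$ maps $L^p$ to $L^2$ with norm $O(\log N)$. By Jensen's inequality applied to $|g|^u$, the same bound holds from $L^{pu}$ to $L^{2u}$ for all $u\ge1$. By symmetry it also holds for $\mathbb E_J\mathbb E_{J'}$.

Let $T=T_1T_2$. Each application of $T$ or $T^*$ therefore multiplies the integrability exponent by $1+\alpha/3$ at modest cost. Once the exponent exceeds $\log N$, the norm is within a constant factor of the sup norm. So for some $k=O(\log\log N)$, both $(TT^*)^k$ and $(T^*T)^k$ map $L^2$ to $L^\infty$ with modest norm. By duality, they also map $L^1$ to $L^2$ with modest norm.

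Obtain $T'$ from $T$ by discarding the singular values below $\eta$. Then $T'=(TT^*)^kT''(T^*T)^k$ with $\|T''\|\le\eta^{1-4k}$, so $T'$ is flat. ∎

**Deleting elements.** Call $Z\subseteq E$ *$\theta$-tame* if every class $Y$, of any type, satisfies $Y\subseteq Z$ or $\mu_Y(Z)\le\theta$.

**Lemma 3.** *Let $1/\theta$ be modest. There is a monotone map $Z\mapsto\overline Z\supseteq Z$ such that $\overline Z$ is $\theta$-tame and $\omega(\overline Z)$ is at most a modest multiple of $\omega(Z)$.*

*Proof.* Assume $\theta\le1/(8R^4)$. Put $\theta_1=\theta$ and $\theta_{j+1}=\theta_j^{4/\alpha}$, and write $\theta_J$ for $\theta_{|J|}$. Let $\overline Z$ be the least superset of $Z$ containing every $J$-class in which it has density above $\theta_J$. This set is tame and depends monotonically on $Z$.

Build $\overline Z$ by adding such classes one at a time, always choosing $|J|$ as large as possible. Let $Z_J$ be the union of the added $J$-classes, and let $Z_\emptyset=Z$.

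When a $J$-class is added, there is a $J'\not\supseteq J$ such that the current part of $Z_{J'}$ has density at least $\beta=\theta_J/R$ in it. Charge the class to $J'$. For $J'\subsetneq J$, the $J$-classes charged to $J'$ have total weight at most $\omega(Z_{J'})/\beta$.

Suppose instead that $J$ and $J'$ are incomparable, and let $X$ be a class of type $K=J\cup J'$. Let $B$ be the union of the $J$-classes in $X$ charged to $J'$. Let $A$ be the part of $Z_{J'}\cap X$ present just before the last of them was added. Then $\mu_X(A)\le\theta_K$, since otherwise $X$ would have had priority. Also $\beta\mu_X(B)\le\mu_X(A\cap B)$, so $\mu_X(A\cup B)\le2\mu_X(A)/\beta$. Now (1) gives
$$\mu_X(B)\le4\beta^{-3}\theta_K^\alpha\,\mu_X(A).$$

Let $\zeta=\max_{J\ne\emptyset}\theta_J^2\,\omega(Z_J)$. We have $\theta_J\le\theta\theta_{J'}^2$ for $\emptyset\ne J'\subsetneq J$, and $\theta_K^\alpha\le\theta\theta_J\theta_{J'}^2$ in the incomparable case. Summing the charges yields
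$$\zeta\le R\theta\,\omega(Z)+4R^4\theta\,\zeta.$$
Hence $\zeta\le\omega(Z)$, and $\omega(\overline Z)\le(1+R\theta_r^{-2})\,\omega(Z)$. ∎

**Systems.** Let $b_i$ be the projection of the $i$-th unit vector onto $L^\perp$. A vector $y$ lies in $L$ exactly when $\sum_iy_ib_i=0$. So $K$ is dependent exactly when $(b_i)_{i\in K}$ is linearly dependent.

A *system* consists of a set $G\subseteq E$ and a $J$-flat subspace $M_J\subseteq\mathcal H$ for each type $J$, subject to two conditions:

- $M_{\{i\}}=\{hb_i:h\text{ is constant on the classes of }\sim_i\}$;
- $M_J=0$ if $|J|\ge2$ and $J$ is not dependent.

Form the external orthogonal sum $V_K=\bigoplus_{J\subseteq K}M_J$, and define
$$S_K:V_K\to\mathcal H,\qquad S_Kv=1_G\sum_{J\subseteq K}v_J.$$
Then $\|S_K\|^2\le R$. For $J\subseteq K$ we view $V_J$ as a subspace of $V_K$. Locality in $V_K$ refers to multiplying all components by the same indicator.

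The type $K$ is *gapped* if $S_K$ has no singular value in $(\delta,\rho)$, where $\delta$ is negligible and $\rho>0$ is constant. In that case $Q_K$ denotes the orthogonal projection onto the span of the right singular vectors with singular value at most $\delta$. It is $K$-local, and we extend it by zero to larger sums. We use common values of $\delta$ and $\rho$ for all gapped types of a system.

**Lemma 4.** *Every system has a $\theta$, with $1/\theta$ modest, such that the following holds for all $\theta$-tame $Z$. Let $S'=1_{E\setminus Z}S_K$, and let $v$ be a combination of right singular vectors of $S'$ with singular values at least $\lambda>0$. Then:*

- *(a) $\|S_Kv-S'v\|\le\|v\|/\log N$.*
- *(b) $\|Q_Jv\|\le(\delta/\lambda)\|v\|$ for every gapped $J\subseteq K$.*

*Moreover, gapped types remain gapped when $G$ is replaced by $G\setminus Z$.*

*Proof.* The vector $v$ is orthogonal to the null space of $S'$, so $v_J$ vanishes on all $J$-classes inside $Z$. Flatness on the other classes gives $\|1_Zv_J\|\le\Lambda\sqrt\theta\,\|v_J\|$ for a modest $\Lambda$. This proves (a) for a suitable $\theta$.

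For (b), write $v=S'^*u$ with $\|u\|\le\|v\|/\lambda$, and use $\|S'Q_J\|\le\delta$.

Finally, let $K$ be gapped and let $v$ be a unit right singular vector of $S'$ with singular value $\lambda>2\delta$. By (b), $\|S_Kv\|\ge\rho\sqrt3/2$. By (a), $\lambda\ge\rho/2$. ∎

The next lemma is the local-to-global step.

**Lemma 5.** *Suppose that all types $J\subsetneq K$ are gapped. There are a constant $C$ and a $K$-local subspace $F\subseteq V_K$, of modest dimension on each $K$-class, such that*
$$\operatorname{dist}(v,F)\le C\Big(\|S_Kv\|+\sum_{J\subsetneq K}\|Q_Jv\|\Big)\quad\text{for all }v\in V_K.\tag{2}$$

*Proof.* Let $\Psi_J=(I-S_J^*S_J/R)^k$ on $V_J$, extended by zero to $V_K$. Because of the gaps, we can choose a constant $k$ with $\sum_{J\subsetneq K}\|\Psi_J-Q_J\|\le1/4$.

Let $\Pi_J$ be the projection onto $M_J$. Expanding the power expresses $\Psi_J$ as a combination of the maps
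$$\Pi_{J_0}1_G\Pi_{J_1}1_G\cdots1_G\Pi_{J_m}:M_{J_m}\to M_{J_0},$$
where $0\le m\le k$ and $J_0,\dots,J_m\subseteq J$. The coefficients depend only on $m$. In the alternating sum
$$T=\sum_{J\subseteq K}(-1)^{|K\setminus J|}\Psi_J,$$
only the terms with $J_0\cup\dots\cup J_m=K$ survive. By Lemma 2, each of them is as close as we wish to a $K$-flat operator. Hence on each $K$-class there is a subspace of modest codimension on which $\|Tv\|\le\|v\|/4$.

Since $\|v-\Psi_Kv\|\le k\|S_Kv\|$, the vectors in this subspace satisfy
$$\|v\|\le k\|S_Kv\|+\sum_{J\subsetneq K}\|Q_Jv\|+\tfrac12\|v\|.$$
So the $K$-local positive semidefinite operator $S_K^*S_K+\sum_{J\subsetneq K}Q_J$ has, on each class, only modestly many eigenvalues below some positive constant. Let $F$ be the span of the corresponding eigenvectors. ∎

To create a gap for $K$, we would like to put the left singular vectors with intermediate singular values into $M_K$. These need not be flat, so we approximate them by flat vectors.

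**Lemma 6.** *Let $K$ be dependent with $|K|\ge2$ and $M_K=0$, and suppose that all types $J\subsetneq K$ are gapped. We can remove weight at most $\omega(E)/(2R)$ from $G$ and choose a $K$-flat $M_K$ so that $K$ becomes gapped. Gapped types not containing $K$ remain gapped.*

*Proof.* Take $\theta$ from Lemma 4, and $F$ and $C$ from Lemma 5. Enlarging $\delta$, assume $\delta\ge\exp(-\log^2N)$. Let $\Sigma$ be the set of powers of two in $[\sqrt\delta,1/(80C)]$, so that $|\Sigma|=O(\log^2N)$. For $Z\subseteq E$ and $\sigma\in\Sigma$ define
$$S'=1_{E\setminus\overline Z}\,S_K,\qquad B_\sigma=(I+S'^*S'/\sigma^2)^{-1},\qquad A_\sigma=S'B_\sigma/\sigma.$$

*Step 1: choosing $Z$.* Let $F_X$ be the part of $F$ supported on the $K$-class $X$. We find a modest $\Lambda$ and a set $Z$ such that
$$|(A_\sigma v)(e)|^2\le\Lambda\|v\|^2/\omega(X)\quad\text{for all }X,\ e\in X,\ v\in F_X,\ \sigma\in\Sigma.\tag{3}$$
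Start with $Z=\emptyset$. While some $e$ violates (3), add it to $Z$.

Consider the potential $\Phi_X=\sum_\sigma\operatorname{tr}(\Pi_{F_X}B_\sigma)$, which lies between $0$ and $|\Sigma|\dim F_X$. As $Z$ grows, $S'^*S'$ decreases, so no potential decreases. Adding $e$ lowers $S'^*S'$ by at least $S'^*1_{\{e\}}S'$. We use the inequality
$$(T-T')^{-1}\succeq T^{-1}+T^{-1}T'T^{-1}\qquad(0\preceq T'\prec T).$$
It shows that $B_\sigma$ increases by at least $A_\sigma^*1_{\{e\}}A_\sigma$. Thus $\Phi_X$ increases by more than $\Lambda\mu_X(e)$.

At termination, therefore, $\mu_X(Z)\le|\Sigma|\dim F_X/\Lambda$ for all $X$. By Lemma 3, a modest $\Lambda$ ensures $\omega(\overline Z)\le\omega(E)/(2R)$. We remove $\overline Z$ from $G$. By Lemma 4, the existing gaps persist.

*Step 2: choosing $M_K$.* Decompose $\mathcal H$ according to the eigenvalues $\lambda$ of $(S'S'^*)^{1/2}$. Let $H_\sigma$ correspond to $\lambda\in[\sigma,2\sigma)$, and let $H_{\rm mid}=\bigoplus_{\sigma\in\Sigma}H_\sigma$. Let $H_{\rm hi}$ and $H_{\rm lo}$ correspond to the larger and the smaller values.

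The operator $A_\sigma$ has the same singular vectors as $S'$, with singular values
$$a_\sigma(\lambda)=\frac{\lambda\sigma}{\lambda^2+\sigma^2}\le\min(\lambda/\sigma,\ \sigma/\lambda).$$
These are at least $2/5$ on $[\sigma,2\sigma)$. So each $h\in H_\sigma$ equals $A_\sigma v$ for a unique $v$ in the corresponding right singular space, and $\|v\|\le3\|h\|$.

Lemma 4 and (2), both applied to the system before the removal, give
$$\operatorname{dist}(v,F)\le C(2\sigma+o(1))\|v\|\le\|v\|/20.$$
Define $\Theta h=A_\sigma\Pi_Fv$. Extend $\Theta$ linearly, letting it be the identity on $H_{\rm hi}\oplus H_{\rm lo}$. Set $M_K=\Theta H_{\rm mid}$.

Let $\sigma_0=\min\Sigma$. Let $\xi(\lambda)$ be either the constant $1$ or $\max(\lambda,\sigma_0)^{-1/2}$, and put $\Xi=\xi((S'S'^*)^{1/2})$. We claim that in both cases
$$\|\Xi(h-\Theta h)\|\le\tfrac12\|\Xi h\|\quad\text{for all }h\in\mathcal H.\tag{4}$$
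Indeed, let $h_\sigma$ be the component of $h$ in $H_\sigma$. Then $h-\Theta h=\sum_\sigma A_\sigma w_\sigma$ with $\|w_\sigma\|\le\frac3{20}\|h_\sigma\|$. By Cauchy–Schwarz,
$$\|\Xi(h-\Theta h)\|^2\le\Big(\sup_\lambda\sum_\sigma\frac{a_\sigma(\lambda)^2\,\xi(\lambda)^2}{\xi(2\sigma)^2}\Big)\sum_\sigma\xi(2\sigma)^2\|w_\sigma\|^2.$$
The ratio $\xi(\lambda)^2/\xi(2\sigma)^2$ equals $1$ in the first case and is at most $2\sigma/\lambda$ in the second. Summing geometric series bounds the supremum by $9$. The last sum is at most $(3/20)^2\|\Xi h\|^2$. This proves (4).

Hence $\Theta$ is invertible, and $\Theta^{-1}$ has norm at most two with respect to both norms $\|\Xi\,\cdot\|$. The map $\Theta$ is $K$-local. For $h\in H_{\rm mid}$ supported on a class $X$, inequality (3) gives
$$\|\Theta h\|_\infty\le3|\Sigma|\sqrt{\Lambda/\omega(X)}\,\|h\|\le6|\Sigma|\sqrt\Lambda\,\|\Theta h\|_{L^2(\mu_X)}.$$
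So $M_K$ is flat. It is supported on the new set $G$.

*Step 3: the gap.* The new operator for $K$ is $\hat S(v,g)=S'v+g$, where $g\in M_K$. Let
$$Y=H_{\rm hi}+M_K=\Theta(H_{\rm hi}\oplus H_{\rm mid}).$$
The singular values belonging to $H_{\rm hi}$ are at least $1/(80C)$, and $\|\Theta^{-1}\|\le2$. Thus $\hat S$ has a right inverse on $Y$ of constant norm. It follows that $\hat S$ has at least $\dim Y$ singular values above a positive constant.

Now use the second choice of $\xi$, for which $\|\Xi S'\|\le R$. For a unit vector $v$, the vector $h=\Theta^{-1}S'v$ has $\|\Xi h\|\le2R$. Its component $h_{\rm lo}$ in $H_{\rm lo}$ therefore has norm at most $2R\sqrt{\sigma_0}$, which is negligible. Since $S'v-h_{\rm lo}\in Y$, the operator $\hat S$ is negligibly close to one of rank at most $\dim Y$. All its remaining singular values are therefore negligible. ∎

*Proof of Theorem 2.* Start with $G=E$ and $M_K=0$ for $|K|\ge2$. All singletons and all types that are not dependent are gapped, because their operators are bounded below. Apply Lemma 6 to the other types in order of increasing size. In the final system every type is gapped, and $|G|\ge\omega(E)/2\ge N^{1-\gamma}$.

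For dependent $K$, consider the operator $T_K=Q_K\sum_{J\subsetneq K}Q_J$ on the range of $Q_K$, where it is positive semidefinite. Let $F_K$ be spanned by its eigenvectors with eigenvalue below a small constant $c$. By Lemma 5 for the final system, every $v\in F_K$ has $\operatorname{dist}(v,F)\le\|v\|/2$. Projection to $F$ is thus injective on $F_K$. So the $K$-local space $F_K$ has modest dimension on each $K$-class.

*Claim.* Every $v$ in the range of $Q_K$ can be written as $v'+\sum_Jf_J$. Here $J$ ranges over the dependent subsets of $K$, $f_J\in F_J$, and each $\|1_Gv'_{\{i\}}\|$ is a negligible multiple of $\|v\|$.

We use induction on $|K|$. If $K$ is not dependent, linear independence of the $b_i$ gives $\|1_Gv_{\{i\}}\|=O(\|S_Kv\|)$, and we take $v'=v$.

Otherwise write $v=f_K+T_Kw$ with $f_K\in F_K$ and $\|w\|\le\|v\|/c$. For $J\subsetneq K$ we have $\|S_KQ_Jw\|\le\delta\|w\|$, so
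$$\|Q_KQ_Jw-Q_Jw\|\le\delta\|w\|/\rho.$$
Hence $v=f_K+\sum_{J\subsetneq K}Q_Jw$ up to a negligible error. Applying the induction hypothesis to each $Q_Jw$ proves the claim.

Let $\mathcal P_K$ consist of the nonempty intersections of $K$-classes with $G$. Let $U_K$ be spanned by the indicators of these parts and by the functions $e\mapsto\langle f_{\{i\}}(e),b_i\rangle$ on $G$, for $f\in F_K$ and $i\in K$. Properties 1 and 2 hold by construction.

A solution $y$ gives a vector in the null space of $S_{[r]}$, with components $y_ib_i$ at the singletons and zero elsewhere. Its norm is $O(\sqrt N\|y\|_\infty)$, and all weights are at least $1/N$. So the claim gives property 3 whenever $b_i\ne0$. If $b_i=0$, then $\{i\}$ is dependent and $y_i|_G\in U_{\{i\}}$. ∎

## 4. Negative results

We first show that Corollary 2 is optimal for every subspace.

**Theorem 3.** *For every nonzero rational subspace $L\subseteq(\mathbb R^s)^r$ there is a finite relation $P\subseteq L$ with $\mathrm{NRD}(P,n)=\Omega(n^{\tau(L)})$. After adding finitely many relations that have deleting kernels with $O(n)$ constraints, the resulting CSP has no kernel of bitsize $O(n^{\tau(L)-\varepsilon})$ for any $\varepsilon>0$, unless NP ⊆ coNP/poly.*

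*Proof.* By linear programming duality there are integers $p\ge3$ and $m$ with $p/m=\tau(L)$, and nonzero rational vectors $\ell^1,\dots,\ell^p\in L$, such that each set $I_i=\{j:\ell^j_i\ne0\}$ has size at most $m$. The vectors need not be distinct. Scale them so that no nonempty subset sums to zero, and put
$$P=\Big\{\sum_jx_j\ell^j:x\in\{0,1\}^p,\ x\ne0\Big\}.$$

Represent the truth values by $0$ and a fixed unit vector. Add the negation relation. For each $i$, add the graph of the map $(x_j)_{j\in I_i}\mapsto\sum_jx_j\ell^j_i$ on Boolean inputs. These relations are defined by unary conditions and linear equations, so Gaussian elimination reduces them to $O(n)$ constraints.

Consider a formula on $k$ variables whose clauses have exactly $p$ literals, with repetitions allowed. Create a variable for each literal, and link opposite literals by negation. For each $i$ and each $I_i$-indexed tuple of literals, create a variable and force it to equal $\sum_jx_j\ell^j_i$, where $x_j$ is the value of the $j$-th literal.

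Each clause is now equivalent to one $P$-constraint. There are $n=O(k^m)$ variables, so Proposition 1 gives the kernel lower bound.

For non-redundancy, take $p$ disjoint groups of $k$ variables and all $k^p$ positive clauses with one variable from each group. Each clause can be falsified alone. The corresponding $P$-constraints are therefore non-redundant. ∎

**Theorem 4.** *For even $q\ge6$ and $\varepsilon>0$, $q$-Coloring with Forbidden Patterns has no kernel of bitsize $O(n^{q/2-\varepsilon})$, unless NP ⊆ coNP/poly.*

*Proof.* Let $p=q/2$, and take a $p$-CNF formula on $k$ variables. Build $p$ layers, each a matching with one edge per variable and one palette edge. Join all pairs of vertices in different layers.

The palette edges form a $q$-clique. Forbid all its colorings except one, in which the palette edge of layer $j$ has colors $2j-1$ and $2j$. Every edge of layer $j$ must then use these two colors, so it encodes one bit.

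Any clause with at most one bit per layer can be expressed as a pattern, using palette edges in the unused layers. Use clauses of length two to make the $p$ copies of each variable agree. Then express each input clause by reading its $j$-th literal in layer $j$. The resulting instance is equivalent to the formula and has $q(k+1)$ vertices, so Proposition 1 applies. ∎

## 5. Conclusions

The linear equations satisfied by a relation can lower its kernel exponent well below its degree. Table 1 summarizes the bounds.

| Constraints | Polynomial method | This paper | Lower bound |
|---|---|---|---|
| BoolBCK | $2$ | $1$ | $1$ |
| Forbidden patterns, even $q\ge6$ | $q-1$ | $q/2$ | $q/2$ |
| Worst relation inside $L$ | its degree | $\tau(L)$ | $\tau(L)$ |

*Table 1. Exponents of $n$, up to $o(1)$. The first lower bound is for deleting kernels. The other two are Theorems 4 and 3.*

Three questions remain. First, is the factor $n^{o(1)}$ in Corollary 1 necessary? Balancedness may still characterize strictly linear non-redundancy. Second, what is the right characterization of near-linear kernels? Theorem 1 gives a sufficient condition only. Third, does Theorem 2 have an analogue over finite fields? Our proof uses real inner products throughout.
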